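\documentclass[10pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}
\usepackage{dsfont}

\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}

\begin{document}

\title[The sharp multilinear local $T(b)$ theorem]{The multilinear local $T(b)$ theorem for standard Calder\'on--Zygmund operators and its sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a local $T(b)$ theorem for $n$-linear forms with standard Calder\'on--Zygmund kernels on $\R^d$. Mirek and Thiele obtained such a theorem in the perfect dyadic model for H\"older tuples of exponents. With testing functions in $L^{p_1},\dots,L^{p_n}$, our theorem holds if and only if $(d-1)\sum_j 1/p_j\le d$. The case $n=2$ settles Hofmann's local $T(b)$ problem without buffer. The answer is positive for all exponents in dimensions one and two, and negative in every higher dimension for exponents close to one.
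\end{abstract}

\maketitle

\section{Introduction}

A $T(b)$ theorem reduces the boundedness of a singular integral to its behaviour on a small supply of non-degenerate functions. Global theorems of this kind go back to \cite{DJ} and \cite{DJS}. Christ \cite{C} discovered that the functions may be chosen anew on every cube. In \cite{AHMTT} his bounded functions were replaced by $L^p$ functions, for perfect dyadic model operators.

On the multilinear side, $T(1)$ theorems are found in \cite{CJ}, \cite{GT}, and global $T(b)$ theorems in \cite{Ha}, \cite{MV}. The local theorems of \cite{GHO}, \cite{HO} require the averages of the testing functions to be compatible on all subcubes. Mirek and Thiele \cite{MT} proved a local theorem in which the testing functions are tied together only by the order in which they are chosen. They treated perfect dyadic forms and exponents with $\sum_j1/p_j=1$, and asked for an extension to standard kernels. We carry out this extension under weaker hypotheses and find all exponents for which the resulting theorem is true.

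Distances are measured in the maximum norm. Cubes have sides parallel to the axes, $\ell(Q)$ is the side length of $Q$, and $tQ$ is the concentric dilate. We write
\[
[f]_Q=|Q|^{-1}\int_Qf,\qquad \|f\|_{p,Q}=[|f|^p]_Q^{1/p}.
\]
Let $d\ge1$, $n\ge2$ and $0<\alpha\le1$. For $x=(x_1,\dots,x_n)\in(\R^d)^n$ put $\delta(x)=\max_{i,j}|x_i-x_j|$. We call
\[
\Lambda(\ff)=\int K(x)\prod_{j=1}^nf_j(x_j)\,dx,\qquad \ff=(f_1,\dots,f_n),
\]
a standard form if its kernel has the following properties.
\begin{enumerate}
\item[(i)] {\it Decay:} $|K(x)|\le\delta(x)^{-d(n-1)}$.
\item[(ii)] {\it Smoothness:} $|K(x)-K(x')|\le|x-x'|^\alpha\delta(x)^{-d(n-1)-\alpha}$ if $|x-x'|\le\delta(x)/4$.
\item[(iii)] {\it Qualitative truncation:} $K$ is bounded. No estimate will depend on $\|K\|_\infty$.
\end{enumerate}
Define $T_j\ff$ by $\Lambda(\ff)=\int f_j\,T_j\ff$, so that $T_j\ff$ ignores the $j$-th entry of $\ff$. We write $\ff\one_Q$ for the tuple with entries $f_i\one_Q$, and $\mathbf 1=(1,\dots,1)$. A H\"older tuple consists of exponents $1<q_j<\infty$ with $\sum_j1/q_j=1$.

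Fix arbitrary exponents $1<p_1,\dots,p_n<\infty$ and a constant $B\ge1$. A {\it testing function of type $j$} on $Q$ is a function $b$ with
\[
\operatorname{supp}b\subseteq Q,\qquad [b]_Q=1,\qquad \|b\|_{p_j,Q}\le B.
\]
A tuple $\bb$ {\it passes the $j$-th test} on $Q$ if
\begin{equation}\label{test}
\|T_j(\bb\one_Q)\|_{p_j',Q}\le B\prod_{i\ne j}\|b_i\|_{p_i,Q}.
\end{equation}
Let $\sigma$ be a permutation of $\{1,\dots,n\}$. A {\it testing system} along $\sigma$ assigns a tuple $\bb$ to every chain of dyadic cubes $Q_1\supseteq\dots\supseteq Q_{n-1}=Q_n$, subject to three conditions.
\begin{enumerate}
\item {\it Normalization:} $b_{\sigma(l)}$ is a testing function of type $\sigma(l)$ on $Q_l$.
\item {\it Interdependence:} $b_{\sigma(l)}$ depends only on $Q_1,\dots,Q_l$.
\item {\it Testing:} $\bb$ passes the tests with indices $\sigma(n-1)$ and $\sigma(n)$ on $Q_n$.
\end{enumerate}
We say that the index $j$ is {\it tested} if there is a testing system along some $\sigma$ with $\sigma(n)=j$, or if $\mathbf 1$ passes the $j$-th test on all dyadic cubes. Systems belonging to different indices need not be related.

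\begin{thm}[Multilinear local $T(b)$ theorem]\label{main}
Suppose that
\begin{equation}\label{range}
(d-1)\sum_{j=1}^n\frac1{p_j}\le d.
\end{equation}
Let $\Lambda$ be a standard form for which every index is tested. Then for every H\"older tuple $(q_j)$ and all bounded compactly supported functions $f_j$,
\begin{equation}\label{bound}
|\Lambda(f_1,\dots,f_n)|\le C\prod_{j=1}^n\|f_j\|_{q_j},
\end{equation}
where $C$ depends only on $n$, $d$, $\alpha$, $B$ and the exponents.
\end{thm}

\begin{thm}[Sharpness]\label{sharp}
Suppose that \eqref{range} fails. Then there are a constant $B$ and a sequence of real standard forms with $\alpha=1$ such that every index is tested with constant $B$, while for every H\"older tuple the best constant in \eqref{bound} tends to infinity.
\end{thm}

The interdependence condition is due to Mirek and Thiele, and their hypotheses imply that every index is tested. Indeed, alternate use of the extension and interchange axioms for their admissible collections produces, for every $j$, a path of the prescribed length $k$ which ends in $j$. For $k=1$ this is our second alternative. For $k\ge2$, this path and the one obtained by interchanging its last two steps give a testing system: one puts the indices missed by the path in front and uses characteristic functions for them. H\"older tuples satisfy \eqref{range}, so Theorem \ref{main} answers the question in \cite{MT}.

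For $n\ge3$ interdependence cannot be omitted. If every $b_i$ could depend on $Q_n$, we could support the functions $b_i\one_{Q_n}$ in well separated subcubes of $Q_n$, and the decay estimate alone would give \eqref{test}.

The restriction \eqref{range} is caused by interactions across the boundary of a cube. It disappears if these are absent or are included in the tests.

\begin{thm}[Perfect forms and buffered tests]\label{variants}
Theorem \ref{main} holds without the assumption \eqref{range} in each of the following cases:
\begin{enumerate}
\item[(a)] $\Lambda$ is a perfect Calder\'on--Zygmund form in the sense of \cite{MT};
\item[(b)] $\Lambda$ is standard, and $Q$ is replaced by $2Q$ throughout \eqref{test}.
\end{enumerate}
\end{thm}

Part (a) contains the main theorem of \cite{MT} and extends it to all exponents. Part (b) for $n=2$ is a theorem of Hyt\"onen and Nazarov \cite{HN}.

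Theorems \ref{main} and \ref{sharp} are new already for a linear operator $T$. A testing system then consists of functions $b_Q^1,b_Q^2$ supported in $Q$ with
\begin{equation}\label{hofmann}
[b_Q^1]_Q=[b^2_Q]_Q=1,\qquad
\|b_Q^1\|_{p,Q}+\|b_Q^2\|_{q,Q}+\|Tb_Q^1\|_{q',Q}+\|T^*b_Q^2\|_{p',Q}\le B.
\end{equation}
Hofmann \cite[Section 3.3.1]{Ho} asked whether \eqref{hofmann} implies $L^2$ boundedness for all $1<p,q<\infty$, as it does in the perfect model. This was proved for $1/p+1/q\le1$ by Auscher and Yang \cite{AY}, and again by Auscher and Routin \cite{AR}, who expressed the belief that it fails for exponents close to one. The solution in \cite{HN} requires the buffer $2Q$. Without buffer, the best known range beyond duality was
\[
\frac1p+\frac1q<1+\frac1{d\max(p,q)},\qquad 1<p,q\le2.
\]
It is due to Martikainen, Mourgoglou and Tolsa \cite{MMT} for antisymmetric kernels and to Merlo, Mourgoglou and Puliatti \cite{MMP} in general. These papers allow non-doubling measures, and they test on non-dyadic cubes or on balls.

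\begin{thm}[Hofmann's problem]\label{linear}
Let $1<p,q<\infty$. For operators with bounded standard kernels on $\R^d$, the conditions \eqref{hofmann} on all dyadic cubes imply a bound for $\|T\|_{L^2\to L^2}$ in terms of $d,\alpha,p,q,B$ if and only if
\[
(d-1)\Big(\frac1p+\frac1q\Big)\le d.
\]
Outside this range there is no such bound even if \eqref{hofmann} holds for all cubes, with $q'$ and $p'$ replaced by $\infty$.
\end{thm}

We comment on the proofs. As in \cite{HN}, we use the testing functions of an adjoint to control truncated operators, and as in \cite{MMT}, we pass to a cube with a well chosen boundary. The range \eqref{range} comes from an estimate on that boundary; a similar gain from choosing a good hypersurface appears in \cite{BS}. We then use trees in the manner of \cite{AHMTT}, but make them so small that the averages of all testing functions are almost constant on each of them. On such a tree the $T(b)$ theorem is a perturbation of the $T(1)$ theorem, and no adapted martingales are needed. The counterexample combines a random walk with an operator that carries errors along thin wires. These two parts were suggested by staircase laminates \cite{F} and by the concentrated Mikado flows of \cite{MS}, respectively.

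Two stronger sets of hypotheses are not addressed by our counterexample. For $n\ge3$ it tests the indices $3,\dots,n$ on characteristic functions, and we do not know whether \eqref{range} remains necessary when testing functions are given along all paths of an admissible collection as in \cite{MT}. Also, we test the operator itself, as in \cite{AR}, \cite{HN}, whereas the theorems of \cite{MMT}, \cite{MMP} ask the same functions to work for all its truncations. Theorem \ref{main} applies under that hypothesis too, by smooth truncation, but we do not claim sharpness there.

\section{Proof of the multilinear local $T(b)$ theorem}

\subsection{General setup}

In this section $C$ and $c$ may depend on $n,d,\alpha,B$ and the exponents, while $C_0$ depends only on $n,d,\alpha$. We use a number $0<\eta<1$, which will be fixed in Section \ref{secmain} in terms of $C_0$. Until then $C$ may also depend on $\eta$.

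Let $\chi$ be a nondecreasing Lipschitz function which equals $0$ on $[0,1/8]$ and $1$ on $[1/4,\infty)$. Put $K^r=\chi(\delta/r)K$, and let $T_j^r$ be the associated operators. For each dyadic side length choose a partition of unity $(\varphi_P)$, indexed by the dyadic cubes of that size, with $\varphi_P\ge0$ supported in $2P$ and $|\nabla\varphi_P|\le C_0/\ell(P)$. The kernel
\[
K_P(x)=\big(K^{\ell(P)}(x)-K^{2\ell(P)}(x)\big)\varphi_P(x_1)
\]
is supported in $(3P)^n$ and satisfies
\begin{equation}\label{piece}
|K_P|\le C_0|P|^{1-n},\qquad |K_P(x)-K_P(x')|\le C_0|P|^{1-n}\big(|x-x'|/\ell(P)\big)^\alpha.
\end{equation}
Its operators are denoted by $T_{P,j}$. For a collection $\cS$ of dyadic cubes, let $\Lambda_\cS$ and $T_{\cS,j}$ have the kernel $\sum_{P\in\cS}K_P$. Then $\Lambda_\cS/C_0$ is a standard form, and $\Lambda=\Lambda_\cD$ for the collection $\cD$ of all dyadic cubes.

Write $\cS(Q)=\{P\in\cS:P\subseteq Q\}$. If $Q$ is dyadic and $|f_i|\le1$ for all $i$, then
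\begin{equation}\label{localize}
|\Lambda_\cS(\ff\one_Q)-\Lambda_{\cS(Q)}(\ff)|\le C_0|Q|.
\end{equation}
Indeed, a cube $P$ with $\ell(P)\le\ell(Q)$ contributes to the difference only if it touches $\partial Q$, and then by at most $C_0|P|$. Of each larger size only boundedly many cubes contribute, each by at most $C_0|Q|^2/|P|$. This argument only requires that at least two entries in the first term of \eqref{localize} be restricted to $Q$.

A {\it tree} is a collection of dyadic cubes which has a largest element, its top, and which contains every dyadic cube lying between one of its elements and the top. A tree $\cS$ is {\it $j$-good} if there is a tuple $\uu$ of integrable functions such that for all $P\in\cS$ and $i\ne j$,
\begin{equation}\label{good}
|[u_i]_P-1|\le\eta,\qquad [|u_i|]_{5P}\le C,\qquad \sup_P|T_j^{\ell(P)}\uu|\le C.
\end{equation}
We shall partition the subcubes of a given cube into good trees and then estimate each tree.

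\subsection{The boundary estimate}

The following lemma is the only place where \eqref{range} is used.

\begin{lem}\label{boundary}
Assume \eqref{range}. Let $P$ be a cube, let $0<\tau\le1/4$, and let $\|f_l\|_{p_l,P}\le1$ for $1\le l\le n$. There is $t\in[1-2\tau,1-\tau]$ such that $P'=tP$ satisfies, for all $i,j$,
\[
\int_{P^n}|\one_{P'}(x_i)-\one_{P'}(x_j)|\,|K(x)|\prod_{l=1}^n|f_l(x_l)|\,dx\le C_\tau|P|.
\]
\end{lem}

\begin{proof}
We may assume that $\ell(P)=1$ and that the $f_l$ vanish outside $P$. Let $M$ be the uncentered maximal operator over cubes, and put $G=1+\sum_l(Mf_l)^{p_l}$. Then $\int_PG\le C$. By Fubini's theorem we can choose $t$ so that, with respect to surface measure on $\Sigma=\partial P'$,
\[
\int_\Sigma G\le C_\tau.
\]
Let $I$ run through the dyadic cubes of side at most $1$ which meet $\Sigma$, and put $m_I=\inf_{3I}G$. If the integrand does not vanish at $x$, then the segment from $x_i$ to $x_j$ meets $\Sigma$. Hence $x\in(3I)^n$ for some $I$ with $\ell(I)/2<\delta(x)\le\ell(I)$. The integral is therefore at most
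\[
C\sum_I|I|\prod_l[|f_l|]_{3I}\le C\sum_I|I|\,m_I^s
\]
for any $s\ge\sum_l1/p_l$. If $d=1$, then $m_I\le C_\tau$ and $\sum_I|I|\le C$, and we are done.

If $d\ge2$, take $s=d/(d-1)$, and let $\mu(\lambda)$ be the surface measure of $\Sigma\cap\{G>\lambda\}$. The sets $3I\cap\Sigma$ with $\ell(I)=r$ have bounded overlap and surface measure at least $cr^{d-1}$. So the cubes of side $r$ with $m_I>\lambda$ have total volume at most $Cr\mu(\lambda)$, and they exist only if $r^{d-1}\le C\mu(\lambda)$. Summation over $r$ gives $\sum_{m_I>\lambda}|I|\le C\mu(\lambda)^s$. By Chebyshev's inequality,
\[
\sum_I|I|\,m_I^s\le C\int_0^\infty(\lambda\mu(\lambda))^{s-1}\mu(\lambda)\,d\lambda\le C\Big(\int_\Sigma G\Big)^s\le C_\tau.\qedhere
\]
\end{proof}

\subsection{The truncated operators}

\begin{lem}\label{cotlar}
Assume \eqref{range}. Let $P$ be a cube, and let $\ff$ be a tuple of compactly supported functions such that $\|T_j\ff\|_{p_j',P}\le C$, and $\|f_l\|_{p_l,\tilde P}\le C$ for all $l\ne j$ and all cubes $\tilde P\supseteq P$. Suppose that one of the following holds:
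\begin{enumerate}
\item[(a)] $\|T_j(\ff\one_P)\|_{1,P}\le C$;
\item[(b)] $f_j$ is a testing function of type $j$ on $P$, and $\|T_i(\ff\one_P)\|_{p_i',P}\le C$ for some $i\ne j$.
\end{enumerate}
Then $|T_j^{\ell(P)}\ff|\le C$ on $P$.
\end{lem}

\begin{proof}
Put $r=\ell(P)$. For $0<\tau\le1/2$, $z\in P$ and $y\in(1-\tau)P$ we claim that
\begin{equation}\label{far}
|T_j^r\ff(z)-T_j\ff(y)+T_j(\ff\one_P)(y)|\le C_\tau.
\end{equation}
The kernel of $T^r_j\ff(z)-T_j^r\ff(y)$ is bounded by $Cr^\alpha(r+\max_{l\neq j}|x_l-z|)^{-d(n-1)-\alpha}$. So this difference is at most $C\sum_{k\ge0}2^{-k\alpha}\prod_{l\ne j}[|f_l|]_{2^kP}\le C$, and we may take $z=y$. The kernel of the expression in \eqref{far} is then $K(\chi(\delta/r)-1+\one_{P^n})$ with $x_j=y$. It vanishes if $\delta<\tau r/4$, and also if some $x_l$ lies outside $3P$. The decay estimate now gives \eqref{far}.

In case (a) we average \eqref{far} over $y\in\frac12P$. In case (b), H\"older's inequality allows us to fix $\tau\le 1/4$ so that the integral of $|f_j|$ over $P\setminus(1-2\tau)P$ is at most $|P|/2$. With $P'$ from Lemma \ref{boundary},
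\[
\Big|\int_{P'}f_j\,T_j(\ff\one_P)-\int_{P'}f_i\,T_i(\ff\one_P)\Big|\le C|P|.
\]
By H\"older's inequality the second integral and $\int_{P'}f_j\,T_j\ff$ are bounded by $C|P|$. Now integrate the expression in \eqref{far} against $f_j(y)$ over $P'$, and use $|\int_{P'}f_j|\ge|P|/2$.
\end{proof}

\subsection{The stopping times}

We first treat a single family of functions.

\begin{lem}\label{stop}
Let $R$ be a dyadic cube. For each $Q\in\cD(R)$ let $b_Q$ be a testing function of type $i$ on $Q$, and let $G_Q\ge0$ satisfy $\int G_Q\le|Q|$. Then $\cD(R)$ can be partitioned into trees, whose tops have total measure at most $C|R|$, with the following property. For each tree there are a cube $Q\in\cD(R)$ containing its top and a number $a$ with $|a|\ge1/2$ such that
\begin{equation}\label{stopped}
|[b_Q/a]_P-1|\le\eta,\qquad [\,|b_Q|^{p_i}+G_Q]_{\tilde P}\le C
\end{equation}
for all $P$ in the tree and all cubes $\tilde P\supseteq P$.
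\end{lem}

\begin{proof}
Start with $Q=R$. The stopping cubes are the maximal dyadic $P\subseteq Q$ such that $|[b_Q]_P|<1/2$ or $P\subseteq\{M(|b_Q|^{p_i}+G_Q)>\lambda\}$. The part $E$ of $Q$ not covered by cubes of the first kind satisfies $|\int_Eb_Q|\ge|Q|/2$, whence $|E|\ge(2B)^{-p_i'}|Q|$. By the weak type inequality for $M$ we can fix $\lambda$ so that the stopping cubes have total measure at most $(1-c)|Q|$. The cubes not contained in a stopping cube form a tree, on which the second bound in \eqref{stopped} holds.

We subdivide this tree. Its first top is $Q$. Given a top $F$, the next tops are the maximal cubes $F'\subset F$ of the tree with $|[b_Q]_{F'}-[b_Q]_F|>\eta/2$. On the subtree with top $F$ the first bound in \eqref{stopped} holds with $a=[b_Q]_F$. Let $\tilde b$ be obtained from $b_Q$ by averaging over each stopping cube. Then $\|\tilde b\|_\infty\le C$, and $\tilde b$ has the same averages as $b_Q$ on the tree. Orthogonality of martingale differences gives
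\[
\frac{\eta^2}4\sum_{F'}|F'|\le\sum_{F'}|[\tilde b]_{F'}-[\tilde b]_F|^2|F'|\le\|\tilde b\|_2^2\le C|Q|.
\]
Now repeat the construction with each stopping cube in place of $Q$, and sum a geometric series.
\end{proof}

\begin{lem}\label{corona}
Assume \eqref{range}. If the index $j$ is tested and $Q_0$ is dyadic, then $\cD(Q_0)$ can be partitioned into $j$-good trees whose tops have total measure at most $C|Q_0|$.
\end{lem}

\begin{proof}
Suppose we are given a testing system along $\sigma$ with $\sigma(n)=j$. We refine the single tree $\cD(Q_0)$ in $n-1$ steps. After $l-1$ steps, each tree $\cS$ comes with a chain $Q_1\supseteq\dots\supseteq Q_{l-1}$ of cubes containing its top $R$. Apply Lemma \ref{stop} in $R$, where $b_Q$ is the function $b_{\sigma(l)}$ determined by $Q_1,\dots,Q_{l-1},Q$. We take $G_Q=0$ if $l<n-1$. If $l=n-1$, we let $G_Q$ be the multiple of $|T_j(\bb\one_Q)|^{p_j'}\one_Q$ with integral $|Q|$, or zero if this function vanishes. Replace $\cS$ by its nonempty intersections with the resulting trees. Each intersection has the same top as the tree from which it came. The associated cube $Q$ belongs to $\cS$, and we call it $Q_l$. Each step multiplies the total measure of the tops by at most $C$.

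Consider a final tree. Let $Q=Q_{n-1}$, let $\bb$ be the tuple of its chain, and put $f_l=b_l\one_Q$ for $l\ne j$. The cube $Q$ belongs to the trees of all earlier steps, so $\|b_l\|_{p_l,Q}\le C$ for $l\neq j$. The $j$-th test gives $\|T_j\ff\|_{p_j',Q}\le C$. By \eqref{stopped}, the general assumptions of Lemma \ref{cotlar} hold for each $P$ in the tree.

Given such a $P$, let $f_j$ be the $j$-th entry of the tuple assigned to the chain $Q_1,\dots,Q_{n-2},P,P$. By interdependence, that tuple agrees with $\ff$ on $P$ in every entry other than $i=\sigma(n-1)$. Its $i$-th test therefore gives condition (b) of Lemma \ref{cotlar}. Dividing each $f_l$, $l\ne j$, by its number $a$ from Lemma \ref{stop}, we obtain \eqref{good}.

If $j$ is tested by $\mathbf 1$, we perform only the last step, with $b_Q=\one_Q$ and $\bb=\mathbf 1$, and use case (a) of Lemma \ref{cotlar}.
\end{proof}

\subsection{The main estimate}\label{secmain}

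Call a tree {\it coherent} if each of its cubes has either all or none of its children in the tree. The cubes of the second kind are its {\it leaves}; they are pairwise disjoint.

\begin{lem}\label{tree}
Let $\eta$ be sufficiently small in terms of $n,d,\alpha$. If $\cS$ is a coherent tree with top $R$ which is $j$-good for every $j$, then $\|T_{\cS,j}\mathbf 1\|_1\le C|R|$ for every $j$.
\end{lem}

\begin{proof}
Put
\[
A=\max_j\sup_{Q\in\cS}|Q|^{-1}\|T_{\cS(Q),j}\mathbf 1\|_1.
\]
This is finite because $K$ is bounded. For dyadic $Q\notin\cS$, the collection $\cS(Q)$ is empty unless $Q\supseteq R$. So by \eqref{localize} we may apply the $T(1)$ theorem, Lemma \ref{tone} below, to $\Lambda_\cS/C_0$. Using \eqref{localize} once more we get
\begin{equation}\label{apriori}
|\Lambda_{\cS(Q)}(\ff)|\le C_0(1+A)|Q|\prod_i\|f_i\|_\infty.
\end{equation}

Fix $j$ and $Q\in\cS$, and let $\uu$ be as in \eqref{good}. Below, $L$ runs through the leaves contained in $Q$. For $i\neq j$ let $\tilde u_i$ equal $[u_i]_L$ on each $L$, equal $u_i$ on the rest of $Q$, and equal $1$ outside $Q$. By \eqref{good} and Lebesgue's differentiation theorem, $\|\tilde u_i-1\|_\infty\le\eta$. Changing one entry at a time in \eqref{apriori} gives
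\begin{equation}\label{small}
\|T_{\cS(Q),j}\mathbf 1-T_{\cS(Q),j}\tilde\uu\|_1\le C_0\eta(1+A)|Q|.
\end{equation}
It remains to show that $\|T_{\cS(Q),j}\tilde\uu\|_1\le C|Q|$. Then $A\le C+C_0\eta(1+A)$, and we fix $\eta$ with $C_0\eta\le1/2$.

The neighbours of $P$ are the dyadic cubes of the same size in $3P$. Call $P\in\cS(Q)$ a boundary cube if it has a neighbour outside $\cS(Q)$. Such a neighbour is either disjoint from $Q$ or strictly contained in a leaf. Thus $P$ touches $\partial Q$, or it touches the boundary of a larger leaf. Consequently
\begin{equation}\label{packing}
\sum_{P\text{ boundary}}|P|\le C|Q|+C\sum_L|L|\le C|Q|.
\end{equation}
For a boundary cube we use the bound $\|T_{P,j}\uu-T_{P,j}\tilde\uu\|_1\le C|P|$. If $P\in\cS(Q)$ is not a boundary cube, then $3P\subseteq Q$, and every leaf meeting $3P$ is contained in $3P$. On $3P$ the function $u_i-\tilde u_i$ is then a sum of pieces supported in leaves $L$, with mean zero and $L^1$ norm at most $C|L|$. Changing one entry at a time and using \eqref{piece}, we obtain
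\[
\|T_{P,j}\uu-T_{P,j}\tilde\uu\|_1\le C\sum_{L\subseteq3P}\big(\ell(L)/\ell(P)\big)^\alpha|L|.
\]
Summation over $P$ gives $\|T_{\cS(Q),j}\uu-T_{\cS(Q),j}\tilde\uu\|_1\le C|Q|$.

Finally we compare $T_{\cS(Q),j}\uu$ with
\[
\Phi=\sum_{P'\in\cS(Q)}\one_{P'}\big(T_j^{\ell(P')}\uu-T_j^{2\ell(P')}\uu\big).
\]
This sum telescopes at each point, so $|\Phi|\le C\one_Q$ by \eqref{good}. Both functions are sums of terms $\one_{P'}T_{P,j}\uu$ over pairs of neighbours. The first sum is over pairs with $P\in\cS(Q)$, and the second over pairs with $P'\in\cS(Q)$. A pair occurring in just one of them contains a boundary cube, and its term has $L^1$ norm at most $C|P|$. By \eqref{packing} the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a dyadic cube $Q_0$ and apply Lemma \ref{corona} for every $j$. Let $\mathcal F$ consist of the tops of all trees in these $n$ partitions, together with the siblings of all tops other than $Q_0$. Then $\sum_{F\in\mathcal F}|F|\le C|Q_0|$. Group the cubes of $\cD(Q_0)$ according to the smallest cube of $\mathcal F$ containing them. This gives coherent trees, each contained in one tree of every partition. Lemma \ref{tree} yields $\|T_{\cD(Q_0),j}\mathbf 1\|_1\le C|Q_0|$ for all $j$. Now apply \eqref{localize} and Lemma \ref{tone}.
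\end{proof}

\subsection{Perfect forms and buffered tests}

We prove Theorem \ref{variants}, starting with (b). In the proof of Lemma \ref{corona} use $\bb\one_{2Q}$ in place of $\bb\one_Q$. In case (b) of Lemma \ref{cotlar} we then have directly
\[
\Big|\int f_j\,T_j(\ff\one_{2P})\Big|=\Big|\int_{2P}f_i\,T_i(\ff\one_{2P})\Big|\le C|P|,
\]
and in case (a) we have $\|T_j(\ff\one_{2P})\|_{1,P}\le C$. Apply \eqref{far} to the cube $2P$ with $\tau=1/2$. This bounds $T_j^{2\ell(P)}\ff$ on $P$, and hence also $T_j^{\ell(P)}\ff$, without Lemma \ref{boundary}. The rest of the proof is unchanged.

The kernel of a perfect form is a sum $\sum_PK_P$, where now $K_P$ is the restriction of $K$ to those $x$ for which $P$ is the smallest dyadic cube containing $x_1,\dots,x_n$. It is constant on products of children of $P$ and bounded by $C_0|P|^{1-n}$. We use these pieces to define $\Lambda_\cS$. Then $\Lambda_\cS/C_0$ is perfect and \eqref{localize} holds. On $P$ define $T_j^{\ell(P)}\ff=T_j\ff-T_j(\ff\one_P)$. This function is constant on $P$. So Lemma \ref{cotlar} follows for all exponents by integrating it against $\one_P$ or $f_j$, and Lemma \ref{corona} follows as before.

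In Lemma \ref{tree} the proof of \eqref{small} is unchanged. If $P\in\cS(Q)$ is not a leaf, then
\[
T_{P,j}\tilde\uu=T_{P,j}\uu=\one_P\big(T_j^{\ell(P)/2}\uu-T_j^{\ell(P)}\uu\big).
\]
These terms telescope, and each leaf $L$ contributes at most $C|L|$ in $L^1$. Hence $\|T_{\cS(Q),j}\tilde\uu\|_1\le C|Q|$, and (a) follows.

\subsection{A standard lemma}

We used the following form of the multilinear $T(1)$ theorem. For completeness we derive it from the linear one by freezing variables, an argument which goes back to \cite{CJ}.

\begin{lem}\label{tone}
Let $\Lambda$ be a standard or perfect form with $\|T_j(\one_Q,\dots,\one_Q)\|_{1,Q}\le A$ for all $j$ and all dyadic $Q$. Then \eqref{bound} holds with constant $C(1+A)$, where $C$ depends only on $n,d,\alpha$ and $(q_j)$.
\end{lem}

\begin{proof}
For $n=2$ this is the local form of the $T(1)$ theorem. See \cite{DJ} and \cite[Theorem 1.5 and Remark 1.7]{Ho} for standard kernels, and \cite{AHMTT}, \cite{LV} for perfect ones. The testing condition passes from dyadic cubes to all cubes by a Whitney decomposition and the decay estimate. The dependence on $A$ follows by dividing the form by $1+A$.

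In general we show by induction on $m$ that $|\Lambda(\ff\one_Q)|\le C(1+A)|Q|$ for dyadic $Q$, provided all $|f_i|\le1$ and at most $m$ entries differ from $1$. The case $m=1$ is the hypothesis. Assume the claim for some $m<n$. Fix $n-2$ entries bounded by $1$, at most $m-1$ of which differ from $1$. Integrating $K$ against them gives a constant multiple of a standard, respectively perfect, bilinear form. By \eqref{localize} and the remark following it, restricting the fixed entries to $Q$ costs at most $C|Q|$ when the other two entries are bounded by $\one_Q$. So the bilinear form satisfies the hypothesis of the lemma with constant $C(1+A)$. It is therefore bounded on $L^r\times L^{r'}$ for $1<r<\infty$, and this gives the claim for $m+1$.

In the last step, $m=n-1$, the fixed entries are arbitrary. Thus \eqref{bound} holds whenever two of the exponents are finite and dual and the others are infinite. Multilinear interpolation gives all H\"older tuples.
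\end{proof}

\section{Proof of the sharpness of the range}

\subsection{General setup}

Put
\[
p=p_1,\qquad q=p_2,\qquad s=\sum_{j=1}^n\frac1{p_j},\qquad\beta=s-\frac1p-\frac1q.
\]
In this section $C$ and $c$ depend only on $n$, $d$ and the exponents. We first construct a large linear operator $S$, with testing functions $f$ for which $Sf$ is controlled in a weighted $L^p$ space instead of $L^{q'}$. We then subtract an operator $E$ at much finer scales. It allows us to cancel $Sf$ inside a cube, at the price of a large error just outside. The remaining $n-2$ variables are added at the end. For $n=2$ we have $\beta=0$, and all weights may be ignored.

Call a function {\it multi-affine} if it is affine in each coordinate. Fix real continuous functions $\xi$ and $\zeta\ge0$ on $\R^d$, supported in $[0,1]^d$ and multi-affine on dyadic cubes of side $1/4$, with
\[
\int\xi=0,\qquad\int\xi^2=\int\zeta=1.
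\]
For a cube $P$, let $\xi_P$ be the function $\xi$ transplanted to $P$ by a translation and dilation of the variable; we use the same notation for other functions on the unit cube. Put
\[
S_Pf=[\zeta_Pf]_P\,\xi_P,\qquad S_P^*f=[\xi_Pf]_P\,\zeta_P.
\]
A step function is a finite linear combination of characteristic functions of dyadic cubes.

\subsection{The first operator}

\begin{prop}\label{first}
Assume $s>1$ and let $U=[0,1)^d$. For each even $N\ge2$ there are a finite sum
\[
S=\sum_{P\in\cD(U)}(\lambda_PS_P+\lambda_P'S_P^*),\qquad0\le\lambda_P,\lambda_P'\le1,
\]
and a function $Z\ge1$, with $Z-1$ a step function supported in $U$, such that the following hold.
\begin{enumerate}
\item[(a)] $[Z]_R\le C\inf_RZ$ for every dyadic cube $R$.
\item[(b)] Every dyadic cube $R$ supports step functions $f_R,g_R$ with $[f_R]_R=[g_R]_R=1$ and
\[
\|f_R\|_p+\|Z^{-\beta}Sf_R\|_p\le C|R|^{1/p},\qquad\|g_R\|_q+\|Z^{-\beta}S^*g_R\|_q\le C|R|^{1/q}.
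\]
We have $f_R=\one_R$ if $R$ is small enough or disjoint from $U$, and $f_R=f_U+\one_{R\setminus U}$ if $R\supseteq U$. The same holds for $g_R$.
\item[(c)] There is a step function $g$ supported in $U$, with $\|g\|_r\le C_r$ for all $r<\infty$, such that
\[
\sum_Pc_P\lambda_P\int\xi_Pg\ge c\gamma\,2^N/N-1
\]
whenever $\gamma>0$ and $\gamma[Z]_P^{-\beta}\le c_P\le1$ for all $P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ be a large integer, to be chosen last. Let $\bar\xi,\bar\zeta$ be obtained by averaging $\xi,\zeta$ over dyadic cubes of side $2^{-L}$, with $\bar\xi$ renormalized so that $\int\bar\xi^2=1$. They differ from $\xi,\zeta$ by at most $C2^{-L}$, and they are bounded by a constant $\Gamma$ independent of $L$. Regard $U$ as a probability space. The step taken at time $t=0,1,\dots$ is the random vector which equals $(\bar\xi_P,\bar\zeta_P)$ on each dyadic cube $P$ of side $2^{-Lt}$. The steps are independent and identically distributed.

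\smallskip\noindent{\it The random walk.}
We group the steps into consecutive phases $k=0,\dots,N$ of random length. Write $\EE_k$ and $\PP_k$ for conditioning on the steps before phase $k$. These steps will determine numbers $0<h_k\le A_k$, with $A_k\ge1$. Put $m_k=\lceil h_k^2\rceil$ and $\mu_k=h_k/\sqrt{m_k}\le1$. The walk of phase $k$ starts at $0$ and has increments $\mu_k\bar\xi_P$. Let $Y_k$ be its value after $m_k$ steps. From that moment on, the phase ends as soon as one of the following happens.
\begin{itemize}
\item The walk has modulus at most $\Gamma\mu_k$. Then the phase {\it succeeds}.
\item Otherwise, the walk has modulus at least $A_k$ or has made $J$ steps. Then the phase {\it fails}.
\end{itemize}
Here $J$ is a large integer. Let $X_k$ be the final value of the walk and $X_k^*$ its largest modulus. Put $M_k=A_k$ after a failure, and $M_k=\min(A_k,\max(h_k,X_k^*))$ after a success.

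Let $\kappa>0$ be small. Group the phases into rounds $\{0,1\},\{2,3\},\dots$. Put $Z_k=\kappa^{-i}$, where $i$ is the number of rounds which are completed before phase $k$ and contain a failure. Define
\[
A_k=2^{N-k}Z_k^\beta,\qquad h_0=A_0,\qquad
h_{k+1}=\begin{cases}\kappa^{1/p}M_k,&k\text{ even},\\ \kappa^{1/q}M_k,&k\text{ odd},\end{cases}
\qquad y_k=\frac{h_k}{A_k}.
\]
For small $\kappa$ we have $y_k\le1$, as required. Set $Z=Z_N$ on $U$. If the step of a cube $P$ belongs to phase $k$, put $\lambda_P=\mu_k/N$ for even $k$ and $\lambda_P'=\mu_k/N$ for odd $k$. All other coefficients vanish.

By Hoeffding's inequality, $\EE_k|Y_k/h_k|^r\le C_r$ for all $r<\infty$. Also $|X_k-Y_k|\le2A_k+\Gamma$. In the same way we see that, conditionally on any time in phase $k$, the remaining increment of the walk has $L^r$ norm at most $C_rA_k$.

By optional stopping, the expected number of steps after the first $m_k$ is at most $(A_k+\Gamma)^2/\mu_k^2$. Since $\kappa^N\le h_k\le A_k\le2^N\kappa^{-N\beta}$, we can choose $J$ independently of $L$ so that $J>m_k$ always, and so that the $\PP_k$-probability of making $J$ steps is at most $y_k$. After its first $m_k$ steps the walk cannot change sign. Hence $\EE_k|X_k|=\EE_k|Y_k|\le h_k$, and Doob's inequality gives
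\begin{equation}\label{tails}
\PP_k(\text{phase $k$ fails})\le2y_k,\qquad\PP_k(M_k\ge\lambda h_k)\le2/\lambda\quad(\lambda>0).
\end{equation}
In particular $M_k/h_k$ has bounded conditional moments of every order less than $1$.

Fix $\theta$ with $1/s<\theta<1$. For $k\le N-2$ put $\nu_k=Z_{k+2}/Z_k$. This ratio is $1$ or $1/\kappa$, and it is $1/\kappa$ if phase $k$ fails. We have
\[
y_{k+2}=4\kappa^{s-\beta}\nu_k^{-\beta}\,\frac{M_k}{h_k}\,\frac{M_{k+1}}{h_{k+1}}\,y_k.
\]
The variable $V_k=1+|X_kY_{k+1}|/(A_kh_{k+1})$ has bounded conditional moments of all orders. H\"older's inequality gives, with $C$ independent of $\kappa$,
\begin{equation}\label{contract}
\EE_k\big(\nu_kV_k^{p+q}y_{k+2}^\theta\big)\le C\big(\kappa^{\theta(s-\beta)}+\kappa^{\theta s-1}\big)y_k^\theta\le\tfrac12y_k^\theta.
\end{equation}
We fix $\kappa$ so small that the last inequality holds. From now on constants may depend on $\kappa$.

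Let $\bar S$ be defined like $S$, with $\bar\xi,\bar\zeta$ in place of $\xi,\zeta$. There are at most $(N+1)J$ steps, so $S-\bar S$ has norm at most $C(N+1)J2^{-L}$ on every $L^r$. We take $L$ so large that it suffices to prove (b) for $\bar S$, and (c) for $\bar\xi_P$ without the term $-1$.

\smallskip\noindent{\it Proof of} (a).
Let $k\le N-2$ be even. By \eqref{contract}, $\EE_k(Z_{k+2}y_{k+2}^\theta)\le\frac12Z_ky_k^\theta$. By \eqref{tails} and $y_{k+1}\le\min(1,y_kM_k/h_k)$,
\[
\EE_k(Z_{k+2}-Z_k)\le CZ_k(y_k+\EE_ky_{k+1})\le CZ_ky_k^\theta.
\]
Summing a geometric series, we get $\EE_lZ\le CZ_l$ for all even $l\le N$. Given a dyadic cube $R\subseteq U$, let $P\supseteq R$ be the smallest dyadic cube whose side is a power of $2^{-L}$. Either $Z$ is constant on $P$, or the step of $P$ belongs to a phase $k<N$. In the latter case let $l$ be the first even number greater than $k$. The event $R$ is determined by the steps before phase $l$, and on $R$ the number $Z_k$ is constant, with $Z_l\le Z_k/\kappa$ and $Z_k\le Z$. Thus $[Z]_R\le C[Z_l]_R\le C\inf_RZ$. The remaining dyadic cubes contain $U$ or are disjoint from it, and for them (a) follows from $[Z]_U\le C$.

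\smallskip\noindent{\it Proof of} (b).
It is enough to treat $R\subseteq U$. If $f$ is supported in $R$, then the terms of $\bar Sf$ with $P\supsetneq R$ have total $L^p$ norm at most $C\|f\|_1\sum_P|P|^{1/p-1}\le C\|f\|_p$. So we need only consider the terms with $P\subseteq R$. We may also assume $\ell(R)=2^{-Lt}$. For other $R$ we add the functions belonging to the largest cubes of this form which tile $R$. In the rest of this argument, norms and expectations are conditional on $R$.

Let $k_0$ be the first even phase which is not finished at time $t$. If there is none, take $f_R=\one_R$. Otherwise put $F_{k_0}=1$, and let $e_{k_0}$ be the increment of the walk of phase $k_0$ from time $t$ on. For even $k>k_0$ put $e_k=F_kX_k$ if phase $k$ fails, and $e_k=0$ if it succeeds. Here the $F_k$ are defined recursively by
\[
F_{k+2}=F_k-e_kY_{k+1}/h_{k+1}^2,\qquad k=k_0,k_0+2,\dots,N-2.
\]
They form a martingale, so $f_R=F_N\one_R$ has mean one on $R$. We claim that
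\begin{equation}\label{errors}
\sum_{k<N}\|e_k/h_{k+1}\|_p\le C,\qquad\text{and hence}\qquad\max_k\|F_k\|_p\le C.
\end{equation}
Either $M_{k_0}=A_{k_0}$ or $M_{k_0}\ge X_{k_0}^*$, so $|e_{k_0}|/M_{k_0}\le2+|e_{k_0}|/A_{k_0}$. This bounds the first term, and also $\|F_{k_0+2}\|_p$. For $k>k_0$, a failure in phase $k$ gives $h_{k+1}=\kappa^{1/p}A_k$. Therefore $|F_{k+2}|^p\le\nu_kV_k^p|F_k|^p$, and by \eqref{contract} the numbers $\EE(|F_k|^py_k^\theta)$ decay geometrically. By \eqref{tails} and H\"older's inequality,
\[
\EE_k|e_k/h_{k+1}|^p\le C|F_k|^py_k^\theta.
\]
This proves \eqref{errors}.

The function $f_R-\one_R$ is a linear combination of those $\bar\xi_P$ which belong to the first $m_{k+1}$ steps of the odd phases $k+1>k_0$. The coefficients are $-e_k/(\mu_{k+1}m_{k+1})$. It follows that the even phase $k$ contributes to $N\bar Sf_R$ the amount $e_k$, up to an error of at most $\Gamma|F_k|$. Phase $k+1$ contributes $-e_k$ times the mean of $m_{k+1}$ independent copies of $\bar\zeta$. This equals $-e_k$ up to an error of $L^p$ norm at most $C\|e_k/h_{k+1}\|_p$. Phases before $k_0$ contribute nothing. By \eqref{errors},
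\[
\|N\bar Sf_R-e_N\|_p\le CN.
\]
Since $A_N=Z^\beta$, we also have $\|Z^{-\beta}e_N\|_p\le C$. This proves the estimate for $f_R$.

The function $g_R$ is constructed in the same way, with $q$ in place of $p$ and with even and odd phases interchanged. In this case phase $N$ cancels the last error $e_{N-1}$.

\smallskip\noindent{\it Proof of} (c).
We have $m_0=4^N$ and $\mu_0=1$. Take $g=2^{-N}Y_0$. By orthogonality, Jensen's inequality and $[Z]_U\le C$,
\[
\sum_Pc_P\lambda_P\int\bar\xi_Pg=\frac{2^{-N}}N\sum_{0\le t<4^N}\ \sum_{\ell(P)=2^{-Lt}}c_P|P|\ge c\gamma\,\frac{2^N}N.\qedhere
\]
\end{proof}

The case $\beta=0$ is of independent interest. It shows, in every dimension, that for $1/p+1/q>1$ one cannot replace $q'$ and $p'$ in \eqref{hofmann} by $p$ and $q$, even with a buffer. The contrary is asserted in the preprint \cite[Theorem 1.3]{LV0}. Proposition 2.1 of that preprint invokes the classical Cotlar inequality, whose constant involves the operator norm; compare the remark after \cite[Lemma 3.2]{HN}.

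\subsection{The second operator}

From now on \eqref{range} fails. Then $d\ge2$, $s>1$, and
\begin{equation}\label{defa}
a:=d/s<d-1.
\end{equation}
Fix $N$. Choose a dyadic length $\ell_0$ so small that $f_R=g_R=\one_R$ for $\ell(R)\le\ell_0$. We also require that on dyadic cubes of side $\ell_0$ all $\xi_P,\zeta_P$ occurring in $S$ are multi-affine, and that $Z$, $g$ and all $f_R,g_R$ with $\ell(R)\ge\ell_0$ are constant.

We dilate everything by a large power of $2$ and keep the notation, so that now $\ell_0\ge100$. Let $\cV=\Z^d\cap\overline U$. For $z\in\cV$ put
\[
H_z(x)=\prod_{l=1}^d\max(0,1-|x_l-z_l|),\qquad w_z=\inf_{z+(-1,1)^d}Z^\beta.
\]
Write $\phi\otimes\psi$ for the operator $f\mapsto\langle f,\psi\rangle\phi$. The kernel $K_S$ of $S$ is determined by its values at lattice points:
\begin{equation}\label{hats}
S=\sum_{z,z'\in\cV}K_S(z',z)\,H_{z'}\otimes H_z,\qquad|K_S(x,y)|\le C(\ell_0+|x-y|)^{-d}.
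\end{equation}
If the dilation is large enough, then for all dyadic $R$ with $\ell(R)\ge\ell_0/8$,
\begin{equation}\label{riemann}
\sum_{z\in\cV}|Sf_R(z)/w_z|^p+\sum_{z\in\cV}|S^*g_R(z)/w_z|^q\le C|R|.
\end{equation}
Indeed, these are Riemann sums for the integrals in Proposition \ref{first}(b), and only finitely many functions $Sf_R$, $S^*g_R$ are involved.

Fix a real nonzero Lipschitz function $\vartheta$, supported in $[0,1]^d$ and orthogonal to all multi-affine functions. We shall place copies $\vartheta_\Delta$ on certain dyadic cubes $\Delta$ of side less than $1$, called {\it boxes}. The construction depends on a small number $\varepsilon>0$ and a large integer $m$, chosen in this order. Inclusions and intersections of cubes are understood up to null sets.

\smallskip\noindent{\it Shells.}
For $z\in\cV$, $1\le t\le2m$ and $r=4^{-t}$, the $t$-th shell of $z$ is the set
\[
\{x:\ r\le|x_l-z_l|\le2r\text{ for all }l\}.
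\]
It consists of $2^d$ boxes of side $r$. Let $\vartheta_{z,t}$ be the sum of the $\vartheta_\Delta$ over these boxes, multiplied by $w_z$ if $t$ is odd. Put
\[
\psi_{z,t}=r^{a/p-d}\vartheta_{z,t},\qquad\phi_{z,t}=r^{a/q-d}\vartheta_{z,t},\qquad\psi_{z,0}=\phi_{z,0}=H_z,
\]
and
\[
E_z=\sum_{t\text{ odd}}\big(\phi_{z,t}\otimes(\psi_{z,t-1}-\psi_{z,t+1})+(\phi_{z,t-1}-\phi_{z,t+1})\otimes\psi_{z,t}\big).
\]

\smallskip\noindent{\it Wires.}
Let $\rho=4^{-2m-1}$. A lattice line is a line through a point of $\Z^d$ parallel to an axis. For $\pi=(z,z')\in\cV^2$, choose a path $x^1=z,x^2,\dots,x^I=z'$ along lattice lines, with steps of length $\rho$, which is monotone in every coordinate. Its length $I$ depends on $\pi$. Choose signs $\epsilon_l$ with $\epsilon_l(z_l'-z_l)\ge0$, and put $\Pi=\prod_l\epsilon_l[\rho,2\rho]$. The dyadic cube $x^i-\Pi$ lies behind $x^i$ in every coordinate, and $x^i+\Pi$ lies ahead of it.

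Subdivide all dyadic cubes of side $\rho$ in the same way into at least $(\#\cV)^2$ congruent dyadic cubes, their number being independent of $m$. Reserve a different position in this subdivision for each $\pi$. Let $\Delta_{\pi,i}^\pm$ be the box in the position of $\pi$ inside $x^i\pm\Pi$. For $1\le i\le I$ put
\[
\psi_{\pi,i}=\varepsilon\rho^{a/p-d}\vartheta_{\Delta^-_{\pi,i}},\qquad\phi_{\pi,i}=\varepsilon\rho^{a/q-d}\vartheta_{\Delta^+_{\pi,i}},\qquad\psi_{\pi,0}=\psi_{z,2m},
\]
and
\[
E_\pi=\sum_{i=1}^I\phi_{\pi,i}\otimes(\psi_{\pi,i-1}-\psi_{\pi,i})+K_S(z',z)\,\phi_{z',2m}\otimes\psi_{\pi,I}.
\]
Finally set
\[
E=\sum_zE_z+\sum_\pi E_\pi,\qquad T=S-E.
\]

The wire boxes lie within distance $2\rho$ of the lattice lines, while the shells keep distance at least $4\rho$ from them. Hence the functions $\psi_{z,t}$ and $\psi_{\pi,i}$ with $t,i\ge1$ have pairwise disjoint supports. So do the functions $\phi_{z,t}$ and $\phi_{\pi,i}$. Each $\vartheta_\Delta$ is orthogonal to all $H_z$ and to all functions which are constant on dyadic unit cubes. In particular $S\vartheta_\Delta=S^*\vartheta_\Delta=0$.

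\subsection{The testing functions}

Call $z\in\cV$ an {\it inner point} of a cube $Q$ if $z+(-1,1)^d\subseteq Q$.

\begin{lem}\label{functions}
Let $m$ be sufficiently large in terms of all previous choices, including $\varepsilon$. Every cube $Q$ with $\ell(Q)>\ell_0$, dyadic or not, supports a function $b$ with
\[
[b]_Q=1,\qquad\|b\|_{p,Q}\le C,\qquad\|Tb\|_{L^\infty(Q)}\le C.
\]
Moreover $|\langle b,H_z\rangle|+|\langle b,\psi_{z,1}\rangle|\le C$ if $z$ is not an inner point of $Q$. The same holds with $q$, $T^*$, $\phi_{z,1}$ in place of $p$, $T$, $\psi_{z,1}$.
\end{lem}

\begin{proof}
Choose a dyadic cube $R\subseteq\frac12Q$ with $\ell(R)\ge\ell(Q)/8$. Put $f=(|Q|/|R|)f_R$ and $u_z=\langle f,H_z\rangle$. Then $\sum_z|u_z|^p\le C|Q|$. If $u_z\ne0$, then $z$ lies in $Q$ at distance at least $\ell(Q)/5$ from $\partial Q$.

We obtain $b$ by adding to $f$ multiples of functions $\vartheta_\Delta$ with $\Delta\subseteq Q$. This changes neither the mean, nor the numbers $u_z$, nor $Sf$. For $\psi=\psi_{z,t}$ or $\psi=\psi_{\pi,i}$ with $t,i\ge1$ we have $\langle f,\psi\rangle=0$. By disjointness of supports we can prescribe the values $\langle b,\psi\rangle$ independently, provided that $Q$ contains a box of $\psi$ whenever the value is nonzero. We prescribe
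\begin{align*}
\langle b,\psi_{z,t}\rangle&=u_z&&\text{for even }t,\\
\langle b,\psi_{\pi,i}\rangle&=u_z\text{ if }\Delta_{\pi,i}^-\subseteq Q,\text{ and }0\text{ otherwise,}&&\text{for }\pi=(z,z'),\\
\langle b,\psi_{z',t}\rangle&=v_{z'}:=\sum_zK_S(z',z)\langle b,\psi_{(z,z'),I}\rangle&&\text{for odd }t.
\end{align*}
The first two lines are clearly permitted. For the third, suppose $v_{z'}\ne0$. Then $Q$ contains a point within distance $2\rho$ of $z'$. An interval of length at least $4r$ which meets $[-r,r]$ contains $[r,2r]$ or $[-2r,-r]$. Hence $Q$ contains a box of every shell of $z'$.

If $z'$ is an inner point, then the last box of each wire ending at $z'$ lies in $Q$, and so $v_{z'}=Sf(z')$. Otherwise $u_{z'}=0$, and \eqref{hats} gives
\begin{equation}\label{outer}
|v_{z'}|+|Sf(z')|\le2\sum_z|K_S(z',z)u_z|\le C.
\end{equation}

We compute $Eb$ on $Q$. The sum defining $E_z$ telescopes, and $E_zb=v_z(H_z-\phi_{z,2m})$. Consider a wire $\pi=(z,z')$ with $u_z\ne0$, so that $\Delta^-_{\pi,1}\subseteq Q$. Suppose that $\Delta^+_{\pi,i}$ meets $Q$. Then in each coordinate the boxes $\Delta^-_{\pi,1},\dots,\Delta_{\pi,i}^-$ move monotonically from the first one towards a point of $Q$, without passing it. So they are all contained in $Q$, and the coefficient of $\phi_{\pi,i}$ in $E_\pi b$ vanishes. If $u_z=0$, then $E_\pi b=0$. Thus $\sum_\pi E_\pi b=\sum_zv_z\phi_{z,2m}$ on $Q$, and
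\[
Tb=\sum_z(Sf(z)-v_z)H_z\qquad\text{on }Q.
\]
The inner points contribute nothing, so this is bounded by \eqref{outer}.

It remains to estimate $\|b-f\|_p^p$. Prescribing the value $v$ on a shell with boxes of side $r$ costs at most $C|v|^pr^{d-a}$, and for odd $t$ at most $C|v/w_z|^pr^{d-a}$. A wire has at most $C_*/\rho$ boxes, and each costs at most $C_*|u_z|^p\rho^{d-a}$, where $C_*$ is independent of $m$ and $Q$. Hence
\[
\|b-f\|_p^p\le C\sum_z\big(|u_z|^p+|v_z/w_z|^p\big)+C_*\rho^{d-1-a}\sum_z|u_z|^p.
\]
By \eqref{defa} we can choose $m$ with $C_*\rho^{d-1-a}\le1$. There are at most $C|Q|$ points with $v_z\ne0$. So \eqref{riemann} and \eqref{outer} give $\|b\|_{p,Q}\le C$.

For the adjoint the wires are traversed backwards. We start from $f=(|Q|/|R|)g_R$ and $u_z=\langle f,H_z\rangle$. For even $t$ we prescribe $\langle b,\phi_{z,t}\rangle=u_z$. For $\pi=(z,z')$ we prescribe $\langle b,\phi_{\pi,i}\rangle=K_S(z',z)u_{z'}$ if $\Delta^+_{\pi,i}\subseteq Q$, and $0$ otherwise. For odd $t$ we prescribe $\langle b,\phi_{z,t}\rangle=v_z:=\sum_{z'}\langle b,\phi_{(z,z'),1}\rangle$. Then $E_z^*b=v_z(H_z-\psi_{z,2m})$, and $\sum_\pi E_\pi^*b=\sum_zv_z\psi_{z,2m}$ on $Q$. The estimates are the same as before.
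\end{proof}

\subsection{The multilinear form}

Let $D(x)$ be the distance from $x$ to the union of the lattice lines, and put
\[
W=ZD^{-a}\ge1,\qquad\omega_j=W^{1/p_j}\quad(3\le j\le n).
\]
Since $a<d-1$, we have $[D^{-a}]_R\le C\inf_RD^{-a}$ for dyadic cubes of side at most $1$, and $Z$ is constant on such cubes. On larger dyadic cubes $[W]_R\le C[Z]_R$ by periodicity of $D$. With Proposition \ref{first}(a) we get
\begin{equation}\label{aone}
[W]_R\le C\inf_RW\qquad\text{for all dyadic }R.
\end{equation}

Expand $T=\sum_\iota T_\iota$ into rank one terms of the following three kinds, and attach a cube $\Omega_\iota$ to each of them.
\begin{enumerate}
\item The multiples of $S_P$ and $S_P^*$. Here $\Omega_\iota=P$.
\item The terms $-\phi_{z,1}\otimes H_z$ and $-H_z\otimes\psi_{z,1}$. Here $\Omega_\iota=z+(-1,1)^d$.
\item The other terms of $-E$, expanded into multiples of $\vartheta_{\Delta'}\otimes\vartheta_\Delta$. The projections of $\Delta$ and $\Delta'$ to each axis are separated by a gap. Its length is at least $r$, where $r=4^{-t-1}$ for two shells $t$ and $t+1$, and $r=\rho$ for a term of $E_\pi$. Let $\Omega_\iota$ be a cube of side $r$ in the product of the gaps. Then every cube which meets both $\Delta$ and $\Delta'$ contains $\Omega_\iota$.
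\end{enumerate}
Define
\begin{equation}\label{form}
\Lambda(\ff)=\sum_\iota\langle T_\iota f_1,f_2\rangle\prod_{j=3}^n\frac{\int\zeta_{\Omega_\iota}f_j}{\int\zeta_{\Omega_\iota}\omega_j}.
\end{equation}
For $n=2$ this is $\langle Tf_1,f_2\rangle$. We verify that the forms $\Lambda/C$, as $N\to\infty$, have the properties stated in Theorem \ref{sharp}.

\smallskip\noindent{\it The kernel.}
Let $r=\ell(\Omega_\iota)$. The kernel of $T_\iota$ is supported in $C\Omega_\iota\times C\Omega_\iota$. Since $a/p+a/q-2d=-d-a\beta$, it is bounded by $Cr^{-d}\inf_{\Omega_\iota}W^\beta$. The denominators in \eqref{form} cancel the last factor. So, apart from the wire terms, each summand of \eqref{form} has a kernel bounded by $Cr^{-d(n-1)}$, with Lipschitz constant $Cr^{-d(n-1)-1}$. The supports at each scale have bounded overlap.

All wire terms have scale $\rho$ and carry a factor $\varepsilon$ or $\varepsilon^2$. Their overlap and their rescaled Lipschitz constants are bounded independently of $m$. We fix $\varepsilon$ so small that their sum obeys the same estimates, and so that $\varepsilon(\#\cV)^2\le1$. Then we fix $m$ by Lemma \ref{functions}. Summation over the scales $r\ge c\,\delta(x)$ shows that $\Lambda/C$ is standard with $\alpha=1$.

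\smallskip\noindent{\it The indices $j\ge3$.}
Let $Q$ be dyadic. We first observe that
\begin{equation}\label{vanish}
\one_QT_\iota\one_Q=\one_QT_\iota^*\one_Q=0\qquad\text{for terms of the third kind.}
\end{equation}
Indeed, $\int_Q\vartheta_\Delta\ne0$ forces $Q\subset\Delta$, and then $Q$ misses the other box.

Now put $f_i=\one_Q$ for all $i\ne j$ in \eqref{form}. The terms of the first kind with $P\subseteq Q$ vanish because $\int\xi=0$. Those of the second kind vanish if $\ell(Q)\ge1$. The remaining terms have $\ell(\Omega_\iota)>\ell(Q)$, and only boundedly many of each scale contribute. They give at most $C\sum_\iota(|Q|/|\Omega_\iota|)^{n-1}\le C$ at each point $x_j$. So $\mathbf 1$ passes the $j$-th test.

\smallskip\noindent{\it The indices $1$ and $2$.}
We construct testing systems along $(3,\dots,n,1,2)$ and $(3,\dots,n,2,1)$. For $j\ge3$ take $b_j=\omega_j\one_{Q_{j-2}}/[\omega_j]_{Q_{j-2}}$. By \eqref{aone} this is a testing function of type $j$. The functions $b_1,b_2$ will depend only on $Q=Q_n$, so interdependence holds.

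By homogeneity of \eqref{test} we may replace $b_j$ by $\omega_j$ for $j\ge3$. Inserting $f_j=\omega_j\one_Q$ in \eqref{form} produces the operator $\tilde T=\sum_\iota c_\iota T_\iota$, where $0\le c_\iota\le1$, and $c_\iota=1$ if $\Omega_\iota\subseteq Q$. Since $\inf_QW^\beta\le\prod_{j\ge3}\|\omega_j\|_{p_j,Q}$, it suffices to find testing functions $b_1,b_2$ with
\begin{equation}\label{final}
|\tilde Tb_1|+|\tilde T^*b_2|\le C\inf_QW^\beta\qquad\text{on }Q.
\end{equation}
If $\ell(Q)\le\ell_0$, take $b_1=b_2=\one_Q$. The terms of the first kind contribute at most $C\ell_0^{-d}|Q|\le C$. Those of the second kind contribute at most $CZ^\beta$, and $Z$ is constant on $Q$. The others vanish by \eqref{vanish}.

If $\ell(Q)>\ell_0$, take the two functions of Lemma \ref{functions}. We must estimate the terms with $c_\iota\ne1$. Those of the first kind matter only if $P\supsetneq Q$, and they contribute at most $C\sum_P|Q|/|P|\le C$. Those of the second kind belong to points $z$ which are not inner. For such $z$ the pairing with $H_z$ vanishes, as we saw in the proof of Lemma \ref{functions}, and the pairing with the first shell is bounded. So they contribute at most $C$. Those of the third kind have kernels vanishing on $Q\times Q$. This proves \eqref{final}.

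\smallskip\noindent{\it The norm.}
Take $f_2=g$, and $f_j=\one_{3U}$ for $j\ne2$. Both $f_1$ and $f_2$ are constant on dyadic unit cubes, so all terms of $E$ vanish in \eqref{form}. Also $S_P^*f_1=0$. Thus
\[
\Lambda(\ff)=\sum_Pc_P\lambda_P\int\xi_Pg,\qquad c_P=\prod_{j\ge3}[\zeta_P\omega_j]_P^{-1}.
\]
We have $1\ge c_P\ge c[W]_P^{-\beta}\ge c[Z]_P^{-\beta}$. By Proposition \ref{first}(c), after dilation,
\[
\Lambda(\ff)\ge(c\,2^N/N-1)|U|.
\]
On the other hand, for each H\"older tuple, $\prod_j\|f_j\|_{q_j}$ is at most $|U|$ times a constant independent of $N$. This proves Theorem \ref{sharp}.

\begin{proof}[Proof of Theorem \ref{linear}]
The equivalence is the case $n=2$ of Theorems \ref{main} and \ref{sharp}. For the last assertion, Lemma \ref{functions} covers all cubes with $\ell(Q)>\ell_0$. For smaller cubes take $b_Q^1=b_Q^2=\one_Q$. Then $|S\one_Q|+|S^*\one_Q|\le C$ by \eqref{hats}. Since $\beta=0$, each rank one term of $E_z$ has norm at most $C$ on $L^\infty$, and each term of $E_\pi$ has norm at most $C\varepsilon$. At any point only boundedly many shell terms and at most $C(\#\cV)^2$ wire terms contribute. So $E$, and likewise $E^*$, has norm at most $C$ on $L^\infty$.
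\end{proof}

\end{document}
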